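# On the uniqueness of almost every geodesic of a $C^{1,\alpha}$ metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a closed surface with a Riemannian metric of class $C^{1,\alpha}$, where $\alpha>1/2$, almost every tangent vector is the initial velocity of exactly one geodesic. The exponent is sharp: for $\alpha<1/2$, every smooth metric is a $C^{1,\alpha}$ limit of metrics for which uniqueness fails on a set of positive measure and smooth approximation does not select a geodesic flow. In dimension $n$, uniqueness holds for $\alpha>1-1/n$.

## 1. Introduction

This paper concerns the geodesic equation

$$
\begin{cases}\ddot\gamma^k+\Gamma^k_{ij}(\gamma)\,\dot\gamma^i\dot\gamma^j=0,\\ \dot\gamma(0)=v,\end{cases}\tag{G}
$$

on a closed smooth manifold $M$ of dimension $n\ge2$. Here $v\in TM$, and $\Gamma^k_{ij}$ are the Christoffel symbols of a Riemannian metric $g$ of class $C^{1,\alpha}$, with $0<\alpha<1$. We equip $TM$ with the Liouville measure $\mu$, given in a chart by $\det g\,dx\,dv$.

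**Definition 1.1.** A *geodesic* is a $C^2$ solution $\gamma:\mathbb R\to M$ of (G). The metric $g$ has the *almost everywhere uniqueness property* if (G) has exactly one solution for $\mu$-a.e. $v\in TM$.

Geodesics exist for every $v$, by Peano's theorem and conservation of speed. They are unique when $g$ is $C^{1,1}$. Below this regularity they can branch, as has been known since the work of Hartman [11] and Hartman and Wintner [12]; see also [16]. For instance, geodesics of $(1+|x|^{1+\alpha})(dt^2+dx^2)$ branch off the line $x=0$. In this example only a null set of initial velocities is affected. This leaves the question: *for which $\alpha$ does every $C^{1,\alpha}$ metric have the almost everywhere uniqueness property?* To our knowledge, the property was not known for any $\alpha<1$.

The general theory of rough vector fields needs a full derivative of $\Gamma$. The theorems of DiPerna and Lions [9] and Ambrosio [1] then give uniqueness among flows of bounded compression. Uniqueness among all solutions is a stronger property. It holds almost everywhere for $W^{1,p}$ fields with bounded divergence when $p$ exceeds the dimension, by Caravenna and Crippa [3], and it can fail for smaller $p$, by Bruè, Colombo and De Lellis [2].

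For Newton's equation $\ddot x=F(x)$ less regularity is needed, because a moving particle averages the force. Champagnat and Jabin [5] obtained a unique flow of bounded compression for bounded forces in $H^{3/4}$; see also Jabin and Masmoudi [13]. The exponent $1/2$ arises in this line of work as a barrier to compactness. The same exponent appears for random Hölder velocity fields in the work of Colombo, Hess-Childs and Rowan [6].

Our first result holds for every metric in the class, and imposes no condition on the competing geodesics.

**Theorem 1.2.** *Let $\alpha>1-1/n$, and let $g$ be a $C^{1,\alpha}$ metric on $M$. Then:*

- *for $\mu$-a.e. $v$ there is exactly one geodesic $\gamma_v$ with $\dot\gamma_v(0)=v$;*
- *the maps $\varphi_s(v)=\dot\gamma_v(s)$ preserve $\mu$;*
- *if smooth metrics $g_j$ converge to $g$ in $C^1$, then their geodesic flows satisfy $\varphi^j_s(v)\to\varphi_s(v)$ for $\mu$-a.e. $v$, locally uniformly in $s$.*

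Our second result shows that, on surfaces, the exponent $1-1/n=1/2$ cannot be lowered.

**Theorem 1.3.** *Let $\alpha<1/2$ and $n\geq 2$. Every $C^{1,\alpha}$ neighbourhood of every smooth metric on $M$ contains a metric $g$ such that:*

- *the set of $v$ for which* (G) *has more than one solution has positive measure;*
- *there are smooth metrics $g_j\to g$ in $C^{1,\alpha}$ and a time $s>0$ such that the maps $\varphi^j_s$ do not converge locally in measure.*

For first-order equations, failure of selection by smoothing was shown for bounded fields by De Lellis and Giri [7], using Depauw's device [8] of accumulating finer and finer stages at a single time. Pitcho [15] obtained a dense set of such fields by grafting a small non-selecting block onto an arbitrary smooth background. We use both devices. The building block has to be different, since a metric depends on position only and must act on an open set of directions at once.

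**Remark 1.4.** For surfaces, the two theorems answer the question for every $\alpha\ne1/2$. We do not settle the endpoint. For $n\ge3$ we do not settle the range $1/2\le\alpha\le1-1/n$.

### 1.1. Outline of ideas

We write geodesics as graphs and look at all nearby curves in the frame of one reference solution $\gamma$. We call $\gamma$ *tame* if the time integral of $\Gamma(\gamma+e)-\Gamma(\gamma)$ is bounded linearly in the displacement $e$. No other solution can branch off a tame one. Estimates of this kind underlie the theory of averaging along irregular curves of Catellier and Gubinelli [4]. Here the curve is not irregular, and the averaging has to come from the initial datum.

Along straight lines, integrating a function of frequency $\nu$ gains a factor $\nu^{-1/2}$ in mean square. This is the dual form of the averaging lemma of Golse, Lions, Perthame and Sentis [10]. Geodesics stay within one wavelength of a straight line only for a time $\nu^{-1/2}$, which is too short. However, solutions near a tame solution are almost straight *in its frame*. We use this on a finite sequence of time scales and recover almost the whole gain.

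This gain makes most solutions tame with a better constant than was assumed, and a continuity argument closes the loop. The exponent $1-1/n$ comes from taking the supremum over all displacements $e$.

For Theorem 1.3, the building block is a curved grating of frequency $\lambda$ and amplitude $\lambda^{-1-\beta}$. It changes the slope of a geodesic by about $\lambda^{-1/2-\beta}$. If $\beta<1/2$, this is enough to shift the geodesic by many wavelengths before it meets the next, coarser grating.

### 1.2. Plan of the paper

Section 2 states a uniqueness theorem for second-order systems and introduces tame solutions. Section 3 proves the averaging estimate. Section 4 shows that most solutions are tame and proves Theorem 1.2. Section 5 contains the construction for Theorem 1.3.

## 2. Preliminaries

### 2.1. Geodesics as graphs

Put $d=n-1$ and take coordinates $(t,x)\in\mathbb R\times\mathbb R^d$, with index $0$ for $t$. A geodesic along which $t$ increases with positive speed is a graph $x=x(t)$ satisfying

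$$
(x^k)''=-\Gamma^k_{ij}\bar p^{\,i}\bar p^{\,j}+(x^k)'\,\Gamma^0_{ij}\bar p^{\,i}\bar p^{\,j},\qquad \bar p=(1,x').
$$

After inserting cut-off functions in $(t,x)$ and in $x'$, this takes the form

$$
x''=P(x')F(t,x),\qquad t\in[0,1].\tag{2.1}
$$

Here $P\in C_c^\infty(\mathbb R^d;\mathbb R^{d\times L})$, and $F:[0,1]\times\mathbb R^d\to\mathbb R^L$ is continuous with $\sup_t\|F(t,\cdot)\|_{C^\alpha}<\infty$. We shall deduce Theorem 1.2 from the following statement.

**Theorem 2.1.** *If $\alpha>d/(d+1)$, then for a.e. $z\in\mathbb R^{2d}$ equation (2.1) has exactly one solution with $(x(0),x'(0))=z$.*

In Sections 2–4 we fix a closed ball $B\subset\mathbb R^{2d}$ and a number $\kappa>0$ such that

$$
\sigma:=\alpha-\frac d{d+1}-(d+4)\kappa>0.\tag{2.2}
$$

Constants $C$ may depend on $d,\alpha,\kappa,B,P$ and on a bound for $\sup_t\|F(t,\cdot)\|_{C^\alpha}$. They never depend on higher norms of $F$. Every solution satisfies $|x''|\le C$.

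When $F$ is smooth in $x$ with bounded derivatives, we write $\gamma_z$ for the solution with datum $z$, and $\Phi_t(z)=(\gamma_z(t),\gamma_z'(t))$. The vector field $(p,P(p)F(t,x))$ has bounded divergence in $(x,p)$. Hence

$$
C^{-1}\le\det D\Phi_t\le C.\tag{2.3}
$$

### 2.2. Tame solutions

For a Lipschitz function $e$ on an interval $J$, set

$$
\|e\|_J=\sup_J|e|+|J|\operatorname{Lip}_J(e).
$$

**Definition 2.2.** A solution $\gamma$ of (2.1) is *tame* on an interval $I$ if, for every interval $J\subset I$ and every Lipschitz $e:J\to\mathbb R^d$,

$$
\Big|\int_J\big[F(t,\gamma+e)-F(t,\gamma)\big]\,dt\Big|\le\|e\|_J .\tag{2.4}
$$

**Lemma 2.3.** *There is $\delta_0\in(0,1]$, with the same dependence as $C$, for which the following holds. Let $\gamma$ be tame on $I=[a,b]$, with $|I|\le\delta_0$. Let $\tilde\gamma$ be any solution, and put $e=\tilde\gamma-\gamma$. Then*

$$
\|e\|_I+\sup_I|e'-e'(a)|\le C\big(|e(a)|+|I|\,|e'(a)|\big).
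$$

**Proof.** Let $D(t)=\int_a^t[F(s,\tilde\gamma)-F(s,\gamma)]\,ds$. Tameness gives $|D|\le\|e\|_I$. We have

$$
e'(t)-e'(a)=\int_a^tP(\gamma')D'\,ds+\int_a^t\big[P(\tilde\gamma')-P(\gamma')\big]F(s,\tilde\gamma)\,ds .
$$

Since $P(\gamma')$ is Lipschitz in time, integration by parts bounds the first term by $C\|e\|_I$. The second is at most $C|I|\sup|e'|$. Thus $\sup|e'-e'(a)|\le C\|e\|_I$, and consequently

$$
\|e\|_I\le|e(a)|+2|I|\sup|e'|\le|e(a)|+2|I|\,|e'(a)|+C|I|\,\|e\|_I .
$$

For small $\delta_0$ the last term is absorbed on the left. $\square$

### 2.3. Band-limited functions

The *spectrum* of a bounded function is the support of its Fourier transform. Choose a nonzero Schwartz function $\phi\ge0$ on $\mathbb R^d$ with spectrum in the unit ball. Writing $\langle y\rangle=(1+|y|^2)^{1/2}$, put

$$
w=\phi*\langle\cdot\rangle^{-d-1},\qquad \chi=\phi*e^{-|\cdot|^2}.
$$

Both functions are strictly positive and have spectrum in the unit ball. Moreover, $w$ is comparable to $\langle\cdot\rangle^{-d-1}$, and $\chi$ is Schwartz. For $r>0$ define

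$$
|h|_r^2=r^{-d}\int|h(y)|^2\,w(y/r)\,dy .
$$

If $h$ is bounded, has spectrum in $\{|\xi|\le2\nu\}$, and $\nu r\ge1$, then

$$
|h(\cdot+y_0)|_r\le C\langle y_0/r\rangle^{\frac{d+1}2}|h|_r,\qquad
|\nabla h|_r\le C\nu|h|_r,\qquad
\sup_{|y|\le r}|h|^2\le C(\nu r)^d|h|_r^2.\tag{2.5}
$$

The first inequality follows from $\langle y+y'\rangle\le2\langle y\rangle\langle y'\rangle$. For the other two, write $h=h*\nu^dH(\nu\,\cdot)$ with a fixed Schwartz function $H$. Then apply Minkowski's inequality and the Cauchy–Schwarz inequality, respectively.

## 3. Averaging along tame solutions

In this section $F$ is smooth in $x$ with bounded derivatives. Fix $\nu\ge4^{1/\kappa}$ and set $r=\nu^{\kappa-1}$. Let $\psi:[0,1]\times\mathbb R^d\to[-1,1]$ be continuous, and suppose that each $\psi(t,\cdot)$ has spectrum in $\{\nu/2\le|\xi|\le2\nu\}$. For a curve $\gamma$ and an interval $J$, define

$$
S(\gamma,J)(y)=\int_J\psi(t,\gamma(t)+y)\,dt .
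$$

### 3.1. Changing the curve

Let $e$ be Lipschitz. Differentiating $s\mapsto S(\gamma,[a,s])(y+e(s))$ gives

$$
S(\gamma+e,[a,t])(y)=S(\gamma,[a,t])(y+e(t))-\int_a^te'(s)\cdot\nabla S(\gamma,[a,s])(y+e(s))\,ds.\tag{3.1}
$$

For a measurable family of curves $\gamma_\omega$, indexed by a measure space, and for $I=[a,b]$, put

$$
\mathcal E(\gamma_\omega;I)=\sup_{t\in I}\int|S(\gamma_\omega,[a,t])|_r^2\,d\omega .
$$

**Lemma 3.1.** *Let $K\ge1$. Suppose that $\sup_I|e_\omega|\le Kr$ and $\nu|I|\operatorname{Lip}_I(e_\omega)\le K$ for every $\omega$. Then*

$$
\mathcal E(\gamma_\omega+e_\omega;I)\le CK^{d+3}\,\mathcal E(\gamma_\omega;I).
$$

**Proof.** By (3.1) and (2.5),

$$
|S(\gamma_\omega+e_\omega,[a,t])|_r\le CK^{\frac{d+1}2}\Big(|S(\gamma_\omega,[a,t])|_r+\frac K{|I|}\int_I|S(\gamma_\omega,[a,s])|_r\,ds\Big).
$$

Take the $L^2(d\omega)$ norm and use Minkowski's inequality. $\square$

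### 3.2. Induction on the length of the interval

Let $T(I)$ be the compact set of $z\in B$ such that $\gamma_z$ is tame on $I$. We also need the neighbours of tame solutions:

$$
A(I,K)=\big\{z\in\mathbb R^{2d}:\ \|\gamma_z-\gamma_{z'}\|_I\le Kr\ \text{ for some }z'\in T(I)\big\}.
$$

If $J\subset I$, then $A(I,K)\subset A(J,K)$. If $|I|\ge r$, then $A(I,K)$ lies in a ball of radius $C_K$. Define

$$
\mathcal M(I,K)=\sup_{t\in I}\int_{A(I,K)}|S(\gamma_z,[a,t])|_r^2\,dz,\qquad I=[a,b].
$$

**Proposition 3.2.** *If $K\geq1$ and $r\le|I|\le\min(\delta_0,\nu^{-\kappa})$, then*

$$
\mathcal M(I,K)\le C_K\,\nu^{2\kappa-1}|I| .
$$

**Proof.** If $|I|\le\nu^{2\kappa-1}$, the claim follows from $|S|\le|I|$. Otherwise, divide $I$ into $N=\lfloor\nu^\kappa\rfloor$ equal intervals $J$. Their length is at least $r$. We shall prove that

$$
\mathcal M(I,K)\le C_K\sum_J\mathcal M(J,K'),\tag{3.2}
$$

where $K'$ depends on $K$ but not on $\nu$ or $I$. Since $N\ge\nu^{\kappa/2}$, at most $\lceil2/\kappa\rceil$ applications of (3.2) lead to the first case. So (3.2) implies the proposition.

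**Step 1** (Straightening). Tile $\mathbb R^d\times\mathbb R^d$ by boxes $Q$, each the product of a cube of side $r$ and a cube of side $r/|I|$. Keep only the boxes that meet $\Phi_a(A(I,K))$. For each of them there is a solution $\gamma_Q$, with datum in $T(I)$, such that

$$
|\gamma_z(a)-\gamma_Q(a)|+|I|\,|\gamma_z'(a)-\gamma_Q'(a)|\le C_Kr\qquad\text{whenever }\Phi_a(z)\in Q.
$$

For such $z$ put $q=\gamma_z'(a)-\gamma_Q'(a)$. By Lemma 2.3 there is $K'$ such that

$$
\|\gamma_z-\gamma_Q\|_I\le K'r\tag{3.3}
$$

and

$$
\gamma_z(s)=\gamma_Q(s)+(s-a)q+e_z(s),\qquad \sup_I|e_z|+\operatorname{Lip}_I(e_z)\le K'r .
$$

Since $\nu r|I|\le1$, Lemma 3.1 allows us to remove $e_z$. We then change variables by $\Phi_a$, using (2.3), and write $q=ru/|I|$. The variable $u$ ranges in a ball of radius $C_K$, on which $\chi$ is bounded below. With $\ell_u(s)=(s-a)ru/|I|$, we obtain

$$
\mathcal M(I,K)\le C_K\sup_{t\in I}\sum_Q|Q|\int\chi(u)\,|S(\gamma_Q+\ell_u,[a,t])|_r^2\,du.\tag{3.4}
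$$

**Step 2** (Orthogonality). For $s,s'\in I$, consider

$$
\iint\psi\big(s,\gamma_Q(s)+\ell_u(s)+y\big)\,\psi\big(s',\gamma_Q(s')+\ell_u(s')+y\big)\,w(y/r)\,\chi(u)\,dy\,du .
$$

As a function of $(y,u)$, the product of the two factors $\psi$ has spectrum in the compact set of points

$$
\Big(\xi+\xi',\ \frac r{|I|}\big[(s-s')\xi+(s'-a)(\xi+\xi')\big]\Big),\qquad \nu/2\le|\xi|,|\xi'|\le2\nu .
$$

The weight has spectrum in the product of the balls of radii $1/r$ and $1$. If these two sets meet, then $r|s-s'|\,|\xi|/|I|\le2$ for some $|\xi|\geq\nu/2$. Therefore the integral vanishes when $|s-s'|>4|I|/N$.

Write $S(\gamma_Q+\ell_u,[a,t])$ as the sum of the terms $S(\gamma_Q+\ell_u,J\cap[a,t])$. In $L^2(w(y/r)\chi(u)\,dy\,du)$, each term is orthogonal to all but at most eleven of them. Thus (3.4) gives

$$
\mathcal M(I,K)\le C_K\sum_J\int\chi(u)\,\mathcal E(\gamma_Q+\ell_u;J)\,du,
$$

where the family is indexed by $Q$, with mass $|Q|$.

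**Step 3** (Return to solutions). On $J$ we have $|\ell_u|\le r|u|$ and $\nu|J|\operatorname{Lip}(\ell_u)=\nu r|u|/N\le2|u|$. Lemma 3.1 and the rapid decay of $\chi$ give

$$
\mathcal M(I,K)\le C_K\sum_J\mathcal E(\gamma_Q;J).
$$

If $\Phi_a(z)\in Q$, then (3.3) gives

$$
\sup_J|\gamma_Q-\gamma_z|\le K'r,\qquad \nu|J|\operatorname{Lip}_J(\gamma_Q-\gamma_z)\le2K'.
$$

It also gives $z\in A(I,K')\subset A(J,K')$. One more application of Lemma 3.1 and (2.3) yields $\mathcal E(\gamma_Q;J)\le C_K\mathcal M(J,K')$. This proves (3.2). $\square$

**Corollary 3.3.** *If $|I|\le\min(\delta_0,\nu^{-\kappa})$ and $\rho\ge1/\nu$, then*

$$
\int_{T(I)}\sup_{|y|\le\rho}|S(\gamma_z,I)(y)|^2\,dz\le C\nu^{(d+2)\kappa-1}(\nu\rho)^d\,|I| .
$$

**Proof.** If $|I|<r$, use $|S|\le|I|$. Otherwise, cover the ball of radius $\rho$ by $C(1+\rho/r)^d$ balls of radius $r$. On the ball with centre $y_0$, apply the last inequality in (2.5), and then Proposition 3.2 to $\psi(t,\cdot+y_0)$. The claim follows because $(1+\rho/r)^d(\nu r)^d\le C\nu^{d\kappa}(\nu\rho)^d$. $\square$

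## 4. Uniqueness

### 4.1. Most solutions are tame

**Proposition 4.1.** *Let $F$ be smooth in $x$ with bounded derivatives, and assume (2.2). For $0<\delta\le1/C$, there is a subset of $B$ of measure at most $C\delta^\kappa$ such that, for all other $z\in B$, the solution $\gamma_z$ is tame on every interval of length at most $\delta$.*

**Proof.** We may assume $\delta\le\min(\delta_0,4^{-1/\kappa})$. Let $\nu_0\in[1/\delta,2/\delta)$ be a power of two. Take a Littlewood–Paley decomposition in $x$,

$$
F=F_{\rm low}+\sum_{\nu\ge\nu_0}F_\nu ,
$$

where $\nu$ runs over powers of two and $F_\nu(t,\cdot)$ has spectrum in $\{\nu/2\le|\xi|\le2\nu\}$. We have

$$
|\nabla F_{\rm low}|\le C\nu_0^{1-\alpha},\qquad|\nabla^kF_\nu|\le C\nu^{k-\alpha}\quad(k=0,1,2).
$$

**Step 1** (The exceptional set). For dyadic $\rho\in[1/\nu,1]$ and an interval $I$, put

$$
m_{\nu,\rho}(z,I)=\sum_{k=0}^2\nu^{-k}\sup_{|y|\le\rho}\Big|\int_I\nabla^kF_\nu(t,\gamma_z(t)+y)\,dt\Big| .
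$$

Define

$$
W_{\nu,\rho}(z)=\sum_{h}\Big(\sum_{|I|=h}\mathbf 1_{T(I)}(z)\,m_{\nu,\rho}(z,I)^2\Big)^{1/2}.
$$

Here $h$ runs over dyadic lengths not exceeding $\min(\delta_0,\nu^{-\kappa})$, and $I$ over dyadic subintervals of $[0,1]$.

For $h\ge1/\nu$ we apply Corollary 3.3 to the components of $\nu^{\alpha-k}\nabla^kF_\nu$. For $h<1/\nu$ we use $m_{\nu,\rho}\le C\nu^{-\alpha}h$. This gives

$$
\|W_{\nu,\rho}\|_{L^2(B)}\le C\,\nu^{-\alpha-\frac12+\frac{(d+2)\kappa}2}(\nu\rho)^{d/2}\log\nu .
$$

There are at most $C\log\nu$ values of $\rho$ for each $\nu$. By Chebyshev's inequality, outside a set of measure $C\nu_0^{-\kappa}$ we have

$$
W_{\nu,\rho}(z)\le\nu^{-\alpha-\frac12+(d+3)\kappa}(\nu\rho)^{d/2}\qquad\text{for all }\nu\ge\nu_0\text{ and all dyadic }\rho\in[1/\nu,1].\tag{4.1}
$$

Fix $z\in B$ satisfying (4.1), and write $\gamma=\gamma_z$.

**Step 2** (All curves in a tube). Suppose that $\gamma$ is tame on $J$, with $|J|\le\delta$. Let $\rho\in[1/\nu,1]$ be dyadic, and let $\|e\|_J\le\rho$. We claim that, for $k=0,1$ and every interval $\tilde J\subset J$,

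$$
\Big|\int_{\tilde J}\nabla^kF_\nu(t,\gamma+e)\,dt\Big|\le C\nu^{k-\alpha-\frac12+(d+4)\kappa}(\nu\rho)^{\frac{d+1}2}.\tag{4.2}
$$

Divide $J$ into $N=\lceil\max(\nu\rho,\nu^\kappa)\rceil$ equal intervals $J'$. Then $|J'|\le\nu^{-\kappa}$ and $\nu|J'|\operatorname{Lip}(e)\le1$. Up to a null set, every interval is a disjoint union of dyadic intervals, with at most two of each length. Hence the identity (3.1), applied to $\nabla^kF_\nu$, shows that

$$
\Big|\int_{\tilde J\cap J'}\nabla^kF_\nu(t,\gamma+e)\,dt\Big|\le C\nu^k\sum_h\ \max_{I\subset J',\,|I|=h}m_{\nu,\rho}(z,I).
$$

The solution $\gamma$ is tame on every $I$ that occurs here. Summing over $J'$ with the Cauchy–Schwarz inequality gives the bound $C\nu^kN^{1/2}W_{\nu,\rho}(z)$. Since $N\le2\nu^{\kappa}\cdot\nu\rho$, inequality (4.2) follows from (4.1).

**Step 3** (Improving the constant). Suppose again that $\gamma$ is tame on $J$, with $|J|\le\delta$. We show that, for every Lipschitz $e$,

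$$
\Big|\int_J\big[F(t,\gamma+e)-F(t,\gamma)\big]\,dt\Big|\le C\delta^{\sigma}\|e\|_J .\tag{4.3}
$$

If $\|e\|_J\ge1/2$, this follows from the boundedness of $F$. Otherwise, we may assume $e\neq0$ and choose a dyadic $\rho$ with $\|e\|_J\le\rho<2\|e\|_J$. The contribution of $F_{\rm low}$ is at most $C\delta\nu_0^{1-\alpha}\rho\le C\delta^\alpha\rho$.

For $\nu_0\le\nu\le1/\rho$, write

$$
F_\nu(t,\gamma+e)-F_\nu(t,\gamma)=\int_0^1\nabla F_\nu(t,\gamma+\theta e)\,e\;d\theta .
$$

Apply (4.2) to $\theta e$, with $k=1$ and radius $1/\nu$. The integral of $\nabla F_\nu(t,\gamma+\theta e)$ over any subinterval of $J$ is then at most $C\nu^{1/2-\alpha+(d+4)\kappa}\le C\nu^{-\sigma}$. Integrating by parts in time against $e$, we find that $F_\nu$ contributes at most $C\rho\nu^{-\sigma}$.

For $\nu\geq\nu_0$ with $\nu>1/\rho$, apply (4.2) with $k=0$, both to $e$ and to the zero function. We also have $|F_\nu|\le C\nu^{-\alpha}$. Since $\min(1,X)\le X^{2/(d+1)}$, the contribution of $F_\nu$ is at most

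$$
C\nu^{-\alpha}\min\Big(1,\ \nu^{-\frac12+(d+4)\kappa}(\nu\rho)^{\frac{d+1}2}\Big)\le C\rho\,\nu^{\frac d{d+1}-\alpha+(d+4)\kappa}=C\rho\nu^{-\sigma}.
$$

Summing over $\nu\ge\nu_0$ proves (4.3).

**Step 4** (Continuity). Let $\Theta(t)$ be the supremum of the ratio between the left and right sides of (2.4), over all $e\ne0$ and all $J\subset[0,t]$ with $|J|\le\delta$. Then $\Theta(0)=0$, and

$$
0\le\Theta(t')-\Theta(t)\le(t'-t)\|\nabla F\|_\infty\qquad\text{for }t\le t'.
$$

So $\Theta$ is continuous. If $\Theta(t)\le1$, then $\gamma$ is tame on all these intervals, and (4.3) gives $\Theta(t)\le C\delta^\sigma\le1/2$. Therefore $\Theta(1)\le1/2$. $\square$

**Proof of Theorem 2.1.** Let $F^j$ be mollifications of $F$ in $x$. They converge uniformly to $F$ and obey the same Hölder bound. Let $E_j$ be the set of $z\in B$ for which the solution associated with $F^j$ is tame on every interval of length at most $\delta$. By Proposition 4.1, the set $E=\limsup_jE_j$ satisfies $|B\setminus E|\le C\delta^\kappa$.

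Let $z\in E$. By the Arzelà–Ascoli theorem, a subsequence of these tame solutions converges in $C^1$ to a solution $\gamma$ of (2.1). Inequality (2.4) passes to the limit. Applying Lemma 2.3 on consecutive intervals of length at most $\delta$, we see that every solution with datum $z$ equals $\gamma$. It remains to let $\delta\to0$ and to enlarge $B$. $\square$

### 4.2. The geodesic flow

**Proof of Theorem 1.2.** **Step 1** (Short times). Let $v_0\ne0$, and choose coordinates in which $v_0=\partial_t$. Since $\Gamma$ is bounded, there are a neighbourhood $U$ of $v_0$ and a time $s_*>0$ such that, on $[0,s_*]$, every geodesic starting in $U$ is a graph of slope less than one inside a fixed compact part of the chart. For suitable cut-offs, these graphs solve (2.1) up to a translation in $t$. They extend to solutions on an interval of length one by Peano's theorem.

A geodesic is determined by its graph and its speed. The set of $v\in U$ admitting two geodesics that differ on $[0,s_*]$ is a countable union of relatively closed sets, by the Arzelà–Ascoli theorem. By Theorem 2.1, it has a null section for each initial value of $t$ and of $dt/ds$. By Fubini's theorem, it is null.

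By compactness, a single $s_*$ gives uniqueness on $[0,s_*]$ for a.e. $v$ in $\Omega=\{1<|v|_g<2\}$.

**Step 2** (Invariance of the measure). Let $g_j\to g$ in $C^1$, with $g_j$ smooth, and let $\mu_j$ be their Liouville measures. Every limit of $g_j$-geodesics is a $g$-geodesic. Hence $\varphi_s^j(v)\to\varphi_s(v)$ uniformly on any compact time interval starting at $0$ on which the geodesic with initial velocity $v$ is unique.

For $f\in C_c(\Omega)$, Liouville's theorem gives $\int f\circ\varphi_s^j\,d\mu_j=\int f\,d\mu_j$. By conservation of speed, the integrands are supported in a fixed compact subset of $\Omega$ for large $j$. Dominated convergence shows that $\varphi_s$ preserves $\mu$ on $\Omega$ for $0\le s\le s_*$.

**Step 3** (All times). By Step 2, for a.e. $v\in\Omega$ all the iterates of $v$ under $\varphi_{s_*}$ avoid the null set of Step 1. The geodesic is then unique on $[0,\infty)$. Reversing and rescaling the parameter gives uniqueness on $\mathbb R$ for a.e. $v\in TM$. The argument of Step 2 now applies for all times and proves the other two assertions. $\square$

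## 5. Branching geodesics

Fix $0<\alpha<\beta<1/2$. In this section constants depend only on $\beta$ and on fixed cut-off functions. A graph $x=x(t)$ is a geodesic of the planar metric $e^{2V}(dt^2+dx^2)$, up to parametrisation, exactly when

$$
x''=(1+x'^2)(\partial_xV-x'\partial_tV).\tag{5.1}
$$

We shall use van der Corput's estimates [17, Chapter VIII, §1.2]. Let $\Psi\in C^2$ have monotone derivative on an interval. Then

$$
\Big|\int a\,e^{i\Psi}dt\Big|\le C\Big(\sup|a|+\int|a'|\Big)\min\Big(\frac1{\inf|\Psi'|},\ \frac1{\inf|\Psi''|^{1/2}}\Big).\tag{5.2}
$$

### 5.1. The building block

Choose $b\in C_c^\infty((-3,3))$ with $b=1$ on $[-2,2]$. For $\lambda$ large, $1\le c\le\lambda^{1-2\beta}$ and $\tau,\theta\in\mathbb R$, define

$$
V(t,x)=\lambda^{-1-\beta}\,b\big(c(t-\tau)\big)\cos\Big(\lambda\big(x-\tfrac c2(t-\tau)^2\big)+\theta\Big),\qquad u=\lambda^{-\beta}(\lambda c)^{-1/2}.\tag{5.3}
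$$

The level curves of the phase are parabolas. Every line of slope at most one is therefore tangent to one of them at a point where $b=1$. The next lemma computes the resulting deflection. It is an instance of the classical scattering on passage through a resonance; see [14].

**Lemma 5.1.** *Let $x$ solve (5.1) and coincide, for $t\le\tau-3/c$, with an affine function $\ell$ of slope $p\in[-1,1]$. If $\lambda$ is large, then its slope for $t\ge\tau+3/c$ is*

$$
p-\sqrt{2\pi}\,u\,(1+p^2)^2\sin\Big(\lambda\Big(\ell(\tau)+\frac{p^2}{2c}\Big)+\theta-\frac\pi4\Big)+O(u\lambda^{-\beta/3}).
$$

**Proof.** As long as $|x'|\le2$, we have $|x''|\le C\lambda^{-\beta}$. So both bounds hold throughout. Put

$$
\Lambda=\lambda c,\qquad h=\Lambda^{-1/2},\qquad t_*=\tau+p/c,\qquad\Psi(t)=\lambda\big(x(t)-\tfrac c2(t-\tau)^2\big)+\theta .
$$

Equation (5.1) reads

$$
x''=-\lambda^{-\beta}a\sin\Psi+R,\qquad a=(1+x'^2)\big(1+x'c(t-\tau)\big)\,b\big(c(t-\tau)\big).
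$$

Here $\sup|a|+\int|a'|\le C$ and $\int|R|\le C\lambda^{-1-\beta}\le Cu\lambda^{-\beta}$.

Since $\Psi''=\lambda(x''-c)\le-\Lambda/2$, estimate (5.2) gives $|x'-p|\le Cu$. Next,

$$
\Psi'=\lambda(x'-p)-\Lambda(t-t_*),\qquad \lambda u\le\lambda^{-\beta}\Lambda h .
$$

Thus $|\Psi'|\ge\Lambda|t-t_*|/2$ when $|t-t_*|\ge h$. By (5.2), the integral of $a\sin\Psi$ over any interval at distance at least $D\ge h$ from $t_*$ is $O(1/(\Lambda D))$. In particular,

$$
|x'(t)-p|\le\frac{C\lambda^{-\beta}}{\Lambda(t_*-t)}+C\lambda^{-1-\beta}\qquad\text{for }\tau-3/c\le t\le t_*-h .
$$

Let $m=\lambda^{\beta/3}$. Integrating this bound, and using $|x'-p|\le Cu$ afterwards, we find

$$
\lambda|x-\ell|\le C\lambda^{-\beta}(\log\lambda+m)\le C\lambda^{-\beta}m\qquad\text{for }t\le t_*+mh .
$$

We also have $cmh\le\lambda^{-\beta}m$. Therefore, on the window $|t-t_*|\le mh$,

$$
\Psi=\Psi_*-\tfrac\Lambda2(t-t_*)^2+O(\lambda^{-\beta}m),\qquad a=(1+p^2)^2+O(\lambda^{-\beta}m),
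$$

where $\Psi_*=\lambda(\ell(\tau)+p^2/(2c))+\theta$.

These errors contribute $O(h\lambda^{-\beta}m^2)=O(h/m)$ to $\int a\sin\Psi$. The complement of the window contributes $O(h/m)$, as do the tails of the Fresnel integral. Hence

$$
\int a\sin\Psi\,dt=\sqrt{2\pi}\,h\,(1+p^2)^2\sin(\Psi_*-\pi/4)+O(h/m).
$$

Since $u=\lambda^{-\beta}h$, the lemma follows. $\square$

### 5.2. The truncations

Let $k_0$ be large. For $k\ge k_0$ put

$$
\lambda_k=2^k,\qquad c_k=k^3,\qquad\eta_k=k^{-8},\qquad I_k=\Big(\frac1{k+1},\frac1k\Big).
$$

Choose $\tau_k$ uniformly in the middle third of $I_k$ and $\theta_k$ uniformly in $[0,2\pi]$, all independently. Let $V_k$ and $u_k$ be given by (5.3). For large $k_0$, the function $V_k$ is supported in $I_k\times\mathbb R$.

We have $|\nabla^iV_k|\le C\lambda_k^{i-1-\beta}$ for $i\le2$. By interpolation,

$$
\|V_k\|_{C^{1,\alpha}}\le C2^{-k(\beta-\alpha)}.\tag{5.4}
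$$

Set $V^j=\sum_{k=k_0}^jV_k$.

**Lemma 5.2.** *Let $k_0$ be sufficiently large and let $j\ge k_0$. Consider the solutions of (5.1) for $V^j$ and for $V^{j+1}$ with the same deterministic datum at $t=0$, of slope at most $1/2$ in absolute value. With probability at least $1/2$, their slopes at $t=1/k_0$ differ by at least $\eta_{k_0}u_{k_0}$.*

**Proof.** The solutions meet the gratings in order of decreasing $k$. Their slopes stay in $[-1,1]$ because $\sum_{k\ge k_0}u_k$ is small. Let $\Delta_k$ be the difference of their slopes at $t=1/k$.

We use the elementary bound

$$
\mathbb P\big(|y+A\sin(\theta+\theta')|\le2\eta\big)\le C(\eta/A)^{1/2},\tag{5.5}
$$

valid for uniformly distributed $\theta$, all $y,\theta'\in\mathbb R$, and all $A,\eta>0$. For large $k_0$, the errors in Lemma 5.1 for the two solutions add up to less than $\eta_ku_k$.

Only one of the solutions is deflected by the grating $j+1$. Lemma 5.1 and (5.5) show that $|\Delta_{j+1}|\ge\eta_{j+1}u_{j+1}$, except with probability at most $Cj^{-2}$.

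Now let $k_0\le k\le j$. Condition on the parameters of index greater than $k$, and suppose that $|\Delta_{k+1}|\ge\eta_{k+1}u_{k+1}$. The two incoming lines are then fixed. The difference $D$ of the two phases in Lemma 5.1 does not depend on $\theta_k$. It is an affine function of $\tau_k$ with slope $\pm\lambda_k\Delta_{k+1}$. Its range has length at least

$$
\tfrac13|I_k|\,\lambda_k\eta_{k+1}u_{k+1}\ge C^{-1}k^{-12}\,2^{k(1/2-\beta)}\ge2\pi .
$$

Hence $|\sin D|\ge\eta_k^{1/2}$, except with probability at most $C\eta_k^{1/2}$.

The two amplitudes $\sqrt{2\pi}(1+p^2)^2$ are at least one. So, when $|\sin D|\ge\eta_k^{1/2}$, Lemma 5.1 gives

$$
\big|\Delta_k-\Delta_{k+1}-u_kA\sin(\theta_k+\theta')\big|\le\eta_ku_k ,
$$

where $A\ge\eta_k^{1/2}$ and $\theta'$ do not depend on $\theta_k$. By (5.5), the conditional probability that $|\Delta_k|<\eta_ku_k$ is at most $C\eta_k^{1/4}=Ck^{-2}$.

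The failure probabilities sum to at most $C/k_0$, which is less than $1/2$ for large $k_0$. $\square$

### 5.3. Conclusion

**Proof of Theorem 1.3.** **Step 1** (The metrics). Let $\bar g$ be a smooth metric. In normal coordinates $y$ at a point, $\bar g=\mathrm{Id}+O(|y|^2)$. Cutting off $\bar g-\mathrm{Id}$ at scale $\varepsilon$ changes the metric by $O(\varepsilon^{1-\alpha})$ in $C^{1,\alpha}$. We may therefore assume that $\bar g$ is Euclidean on a cube $(-3\rho,3\rho)^n$, with coordinates $(t,x,\hat x)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$.

Let $\zeta(x,\hat x)$ be a smooth cut-off supported in $(-3\rho,3\rho)^{n-1}$ and equal to one on $[-2\rho,2\rho]^{n-1}$. For $1/k_0<\rho/4$, define

$$
g_j=e^{2\zeta V^j}(dt^2+dx^2)+|d\hat x|^2
$$

in the cube, and $g_j=\bar g$ elsewhere. These metrics are smooth. By (5.4), they converge in $C^{1,\alpha}$ to a metric $g$. Moreover, $g$ and all the $g_j$ tend to $\bar g$ in $C^{1,\alpha}$ as $k_0\to\infty$, uniformly in $j$ and in the random parameters.

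Let $U\subset TM$ be a small relatively compact neighbourhood of the vector $\partial_t$ at the point $(-\rho/4,0,0)$. For large $k_0$, each $g_j$-geodesic starting in $U$ stays $C^1$-close to a straight line for parameters in $[0,\rho]$. In particular, it remains in the region where $\zeta=1$ and ends in the flat region $t>1/k_0$. Along it the metric is a product, so its projection to the $(t,x)$-plane is a graph solving (5.1) with $V=V^j$.

**Step 2** (Choice of the parameters). Let $U_j$ be the set of $v\in U$ for which the slopes $dx/dt$ of $\varphi_\rho^j(v)$ and $\varphi_\rho^{j+1}(v)$ differ by at least $\eta_{k_0}u_{k_0}$. Lemma 5.2 and Fubini's theorem give $\mathbb E\,\mu(U_j)\ge\mu(U)/2$. By Fatou's lemma applied to $\mu(U)-\mu(U_j)$, there is a choice of the parameters for which

$$
\limsup_{j\to\infty}\mu(U_j)\ge\mu(U)/2 .
$$

Fix this choice. The maps $\varphi^j_\rho$ are not Cauchy in measure on $U$, which proves the second assertion.

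The set $\limsup_jU_j$ has measure at least $\mu(U)/2$. Let $v$ belong to it. Along a subsequence of the indices with $v\in U_j$, the geodesics of $g_j$ and those of $g_{j+1}$ with initial velocity $v$ both converge in $C^1([0,\rho])$. The two limits are geodesics of $g$ with the same initial velocity, and their final slopes differ by at least $\eta_{k_0}u_{k_0}$. Extending them to $\mathbb R$ proves the first assertion. $\square$

## References

[1] L. Ambrosio, Transport equation and Cauchy problem for $BV$ vector fields, *Invent. Math.* 158 (2004).

[2] E. Bruè, M. Colombo, C. De Lellis, Positive solutions of transport equations and classical nonuniqueness of characteristic curves, *Arch. Ration. Mech. Anal.* 240 (2021).

[3] L. Caravenna, G. Crippa, A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation, *Comm. Partial Differential Equations* 46 (2021).

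[4] R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, *Stochastic Process. Appl.* 126 (2016).

[5] N. Champagnat, P.-E. Jabin, Well posedness in any dimension for Hamiltonian flows with non $BV$ force terms, *Comm. Partial Differential Equations* 35 (2010).

[6] M. Colombo, E. Hess-Childs, K. Rowan, Effective Lagrangian regularity and the uniqueness threshold for random Hölder velocity fields, arXiv:2608.05931.

[7] C. De Lellis, V. Giri, Smoothing does not give a selection principle for transport equations with bounded autonomous fields, *Ann. Math. Québec* 46 (2022).

[8] N. Depauw, Non unicité des solutions bornées pour un champ de vecteurs $BV$ en dehors d'un hyperplan, *C. R. Math. Acad. Sci. Paris* 337 (2003).

[9] R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

[10] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988).

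[11] P. Hartman, On the local uniqueness of geodesics, *Amer. J. Math.* 72 (1950).

[12] P. Hartman, A. Wintner, On the problems of geodesics in the small, *Amer. J. Math.* 73 (1951).

[13] P.-E. Jabin, N. Masmoudi, DiPerna–Lions flow for relativistic particles in an electromagnetic field, *Arch. Ration. Mech. Anal.* 217 (2015).

[14] A. I. Neishtadt, Averaging, passage through resonances, and capture into resonance in two-frequency systems, *Russian Math. Surveys* 69 (2014).

[15] J. Pitcho, On the lack of selection for the transport equation over a dense set of vector fields, arXiv preprint (2024).

[16] C. Sämann, R. Steinbauer, On geodesics in low regularity, *J. Phys. Conf. Ser.* 968 (2018).

[17] E. M. Stein, *Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals*, Princeton University Press, 1993.
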